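\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\BC{\mathbb C}
\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\bT{\mathbb T}
\def\cS{\mathscr S}
\def\cR{\mathcal R}
\def\cO{\mathcal O}
\def\cK{\mathcal K}
\def\cA{\mathcal A}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\W{\mathsf W}
\def\B{\mathsf B}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\SL{\mathrm{SL}_2}
\def\al{\alpha}
\def\ve{\varepsilon}
\def\ot{\otimes}
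\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Skein modules of toroidal 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kauffman bracket skein module of a closed oriented 3-manifold containing an incompressible torus or an essential sphere is neither finitely generated nor free over $\BZ[q^{\pm1}]$. Together with the known Seifert case, this establishes the finite generation conjecture of Detcherry, Kalfagianni and Sikora for all closed 3-manifolds which are not hyperbolic. The main case is that of a torus which is invisible to the $\SL(\BC)$-character variety. We split the manifold along tori, map the skein module of each piece to a module over quantum tori, and glue these maps by a tensor product. The classical limit of the resulting linear form is a collection of representations which cannot be glued, and we deduce that the form has unbounded denominators.
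\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the effect of an incompressible torus on the skein module of a closed 3-manifold. We approach it by splitting and gluing, treating gluing as a tensor product as Costantino and L\^e \cite{CL} do for surfaces. In place of ideal arcs we cut along tori, and in place of ideal triangles we have the geometric pieces of the manifold.

\subsection{Skein modules and essential surfaces}
Let $\cR=\BZ[q^{\pm1}]$. The skein module $\cS(M)$ of an oriented 3-manifold $M$, defined by Przytycki and Turaev, is spanned over $\cR$ by the isotopy classes of framed links in $M$, subject to
\[
L_\times=qL_0+q^{-1}L_\infty,\qquad L\sqcup\bigcirc=(-q^2-q^{-2})L .
\]
For closed $M$ it has finite rank \cite{GJS,BD2}, but it need not be finitely generated. The question of how its structure reflects the essential surfaces of $M$, and in particular the tori, goes back to Przytycki \cite[Problem 1.92]{Ki}. Detcherry, Kalfagianni and Sikora \cite{DKS1,DKS2} proposed the following answer.

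\begin{conjecture}
For a closed oriented 3-manifold $M$, the $\cR$-module $\cS(M)$ is finitely generated if and only if $M$ is irreducible and non-Haken.
\end{conjecture}

They proved it for Seifert manifolds \cite{DKS2}. It also holds when the $\SL(\BC)$-character variety $X(M)$ is infinite: such a manifold is reducible or Haken, and $\cS(M)$ is not finitely generated by Bullock's theorem \cite{Bu}. However, an incompressible torus need not produce a curve of characters. Motegi \cite{Mo} found toroidal manifolds with no irreducible $\SL(\BC)$-representation at all.

\subsection{Incompressible tori}
We show that the skein module detects every incompressible torus.

\begin{thm}[Theorem \ref{t.main}]\label{thm.1}
If a closed oriented 3-manifold $M$ contains an incompressible torus or an essential sphere, then $\cS(M)$ is neither finitely generated nor free over $\cR$.
\end{thm}

\begin{thm}[Corollary \ref{c.conj}]
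The Conjecture holds for every closed oriented 3-manifold which is not hyperbolic.
\end{thm}

We prove nothing here about closed hyperbolic manifolds. Theorem \ref{thm.1} is deduced from a more precise statement, which explains what replaces the missing curve of characters. Make $\BC((t))$ an $\cR$-algebra by setting $q=-\exp(t^2)$.

\begin{thm}[Theorem \ref{t.unbounded}]\label{thm.3}
Suppose $M$ is closed, irreducible and toroidal, and $X(M)$ is finite. There is an $\cR$-linear map $\phi:\cS(M)\to\BC((t))$ whose values on links have poles of arbitrarily high order.
\end{thm}

We now describe the three steps of the proof.

\subsection{Splitting and tensor products}
In \cite[Section 4]{CL} the skein algebra of a surface cut along an ideal arc is recovered, for generic $q$, as a tensor product of the stated skein algebras of the pieces. The analog for a separating torus $T$ is the isomorphism
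\[
\cS(Y_1\cup_TY_2)\cong\cS(Y_1)\ot_{\cS(T)}\cS(Y_2),
\]
valid over a field in which $q$ is not a root of unity (Theorem \ref{t.split}). To remove $n$ intersection points of a link with $T$ one divides by $q^{2n}-1$. The content of Theorem \ref{thm.3} is that denominators of this kind cannot be avoided.

\subsection{Trace maps of the pieces}
In \cite[Section 7]{CL} the quantum trace of a surface is assembled from maps of ideal triangles to quantum tori. We cut $M$ into solid tori, products of a pair of pants with a circle, and cusped hyperbolic manifolds. For each piece we construct a map from its skein module to an explicit module over the quantum tori of its boundary (Propositions \ref{p.solid} and \ref{p.pants}, and Theorem \ref{t.hyp}). A spin structure on $M$ makes the targets match, and contracting the maps gives $\phi$.

\subsection{Classical limit}
For surfaces, the classical limit of the splitting theorem is a van Kampen theorem for bundles trivialized along the cut \cite[Section 8]{CL}. The skein algebra of a torus records only traces. Hence two parabolic representations with different cusp shapes can be paired in the quantum theory, although they cannot be glued. The form $\phi$ is built from such representations. On the other hand, we show that a linear form with bounded denominators is supported on actual characters of $M$ (Proposition \ref{p.support}). The comparison of these two facts proves Theorem \ref{thm.3}.

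\subsection{Related results}
The closest earlier works are \cite{DKS2} and the paper of Belletti and Detcherry \cite{BD1}, which obtains torsion in skein modules from large character varieties, and from spheres and tori under hypotheses on representations. Kalfagianni \cite{Ka} studies torsion for manifolds with a non-separating surface of high genus. A discrepancy between quantum and classical invariants of toroidal manifolds also appears in the counterexamples to the AJ conjecture of Li, Li and Sun \cite{LLS}, which we do not use.

The splitting homomorphism for surfaces is due to L\^e \cite{Le}. Theorem \ref{t.split} is not new in substance, since it follows from the description of the skein category of the torus by Gunningham, Jordan and Vazirani \cite{GJV}; we include a short proof. The use of Heegaard splittings and deformation quantization modules \cite{KS} to study skein modules near $q=-1$ comes from \cite{GJS}. The pairings of Section \ref{s.seifert} are an algebraic form of formal Gaussian integration, compare \cite{DG}. Characters in positive characteristic, which we use for spheres, were applied to the detection of surfaces by Garden and Tillmann \cite{GT}.

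\section{Splitting along a torus}\label{s.split}

In this section we recall the classical limit of skein modules and the skein algebra of the torus. We then express gluing along a torus as a tensor product.

\subsection{Notations}
Manifolds are compact and oriented, and 3-manifolds are connected. For a commutative $\cR$-algebra $k$ let $\cS(Y;k)=\cS(Y)\ot_\cR k$. We set
\[
\cO=\BC[[t]],\quad \cK=\BC((t)),\quad h=t^2,\quad v=e^h,\quad q=-v .
\]
For a surface $\Sigma$ we write $\cS(\Sigma)$ for the algebra $\cS(\Sigma\times[0,1])$. It is free over $\cR$, with a basis of multicurves. In particular the skein module of a handlebody is free. The module $\cS(Y)$ is a left module over $\cS(\partial Y)$. The empty link is denoted by $\emptyset$.

\subsection{Character varieties}
Let $X(Y)$ be the quotient of the scheme $\mathrm{Hom}(\pi_1Y,\SL(\BC))$ by conjugation, in the sense of invariant theory. By \cite{Bu,PS}, the specialization $\cS(Y;\BC)$ at $q=-1$ is the coordinate ring of $X(Y)$. The product is given by disjoint union, and a knot $\gamma$ corresponds to the function $\rho\mapsto-\tr\rho(\gamma)$. For $x\in\cS(Y;\cO)$ we denote by $x(\rho)$ the value at $\rho$ of the reduction of $x$ modulo $t$.

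\subsection{The quantum torus}
For an oriented torus $T$ let $\bT=\bT(T)$ be the algebra with basis $\{e_\gamma\mid\gamma\in H_1(T;\BZ)\}$ and product
\[
e_\al e_\beta=v^{\al\cdot\beta}e_{\al+\beta}.
\]
By Frohman and Gelca \cite{FG}, sending an essential simple curve $\gamma$ to $-(e_\gamma+e_{-\gamma})$ identifies $\cS(T)$ with the subalgebra of $\bT$ fixed by the involution $e_\gamma\mapsto e_{-\gamma}$. Reversing the orientation of $T$ replaces both algebras by their opposites. So when two manifolds are glued along $T$, we regard one skein module as a right module and the other as a left module. A bilinear form on a right and a left module is {\em balanced} if $\la xa,y\ra=\la x,ay\ra$.

\subsection{The splitting theorem}
For each $n$ fix $n$ framed points in $T$. Let $\mathcal C(m,n)$ be the skein module of framed tangles in $T\times[0,1]$ joining $m$ points to $n$ points.

\begin{lemma}\label{l.factor}
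Over a field in which $q$ is not a root of unity, for every even $n$ the identity of $\mathcal C(n,n)$ is a finite sum $\sum a_ib_i$ with $a_i\in\mathcal C(n,0)$ and $b_i\in\mathcal C(0,n)$.
\end{lemma}

\begin{proof}
Let $n\ge2$, and let $Q$ be the quotient of $\mathcal C(n,n)$ by the span of the tangles which factor through fewer than $n$ points. By induction it suffices to show that $Q=0$.

Put the points on the diagonal of $T=\BR^2/\BZ^2$ and frame all braids by a constant vector field transverse to the diagonal. This maps the braid group of $T$ to the units of $Q$. Let $X_i$ and $Y_i$ move the $i$-th point along a horizontal and a vertical circle, and let $\sigma_i$ be the standard half twists. In the braid group, $X_{i+1}X_i^{-1}$ is a product of conjugates of $\sigma_i^{\pm1}$, the commutator of $X_2$ and $Y_1$ is conjugate to $\sigma_1^{\pm2}$, and the translation $X_1\cdots X_n$ is central; see \cite{Bi}.

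By the skein relation each $\sigma_i$ is the scalar $q^{\pm1}$ in $Q$. Hence $X_2Y_1=q^{\pm2}Y_1X_2$ in $Q$, while $X_2^n$ is a scalar multiple of $X_1\cdots X_n$ and so commutes with $Y_1$. Thus $q^{2n}-1$ annihilates $Q$.
\end{proof}

\begin{theorem}\label{t.split}
Suppose a torus $T$ separates $Y$ into $Y_1$ and $Y_2$. Over a field in which $q$ is not a root of unity, taking the union of links gives an isomorphism
\[
\cS(Y_1)\ot_{\cS(T)}\cS(Y_2)\longrightarrow\cS(Y).
\]
\end{theorem}

\begin{proof}
Let $\cS(Y_i,n)$ be the skein module of tangles in $Y_i$ ending at the $n$ chosen points. It is zero for odd $n$. The excision theorem (\cite{Wa}, see \cite[Section 2]{GJS}) says that $\cS(Y)$ is the quotient of $\bigoplus_n\cS(Y_1,n)\ot\cS(Y_2,n)$ by the relations $xf\ot y=x\ot fy$ for $f\in\mathcal C(m,n)$. On the $n$-th summand define
\[
\theta(x\ot y)=\sum_i xa_i\ot b_iy\ \in\ \cS(Y_1)\ot_{\cS(T)}\cS(Y_2),
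\]
with $a_i,b_i$ as in Lemma \ref{l.factor}. If $\sum a_j'b_j'$ is the chosen expression for $m$ points, then $b'_jfa_i\in\cS(T)$, and
\[
\theta(xf\ot y)=\sum_{i,j}xa_j'(b_j'fa_i)\ot b_iy=\sum_{i,j}xa_j'\ot(b_j'fa_i)b_iy=\theta(x\ot fy).
\]
So $\theta$ is defined on $\cS(Y)$, and it is inverse to the map in the statement.
\end{proof}

The isomorphism respects the actions of the remaining boundary components. Therefore it can be iterated along any family of disjoint separating tori.

\section{Trace maps of Seifert pieces}\label{s.seifert}

We introduce two families of modules over the quantum torus, together with pairings between them. We then construct the trace maps of the solid torus and of the product of a pair of pants with a circle. In this section the ground ring is $\cO$.

\subsection{Two families of modules}
For a primitive class $\al\in H_1(T;\BZ)$ and a sign $\ve$ let
\[
V(\al,\ve)=\bT/\bT(e_\al-\ve).
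\]
Let $\W=\W(T)$ be the Weyl algebra over $\BC$ generated by $H_1(T;\BC)$, with relations $[\al,\beta]=2\,\al\cdot\beta$. For a line $\ell\subset H_1(T;\BC)$ let
\[
F(\ell)=\W/\W\ell .
\]
Each character $\chi:H_1(T;\BZ)\to\BC^*$ gives an algebra homomorphism
\[
\iota_\chi:\bT\to\W[[t]],\qquad e_\gamma\mapsto\chi(\gamma)\exp(t\gamma),
\]
and hence an action of $\bT$ on $F(\ell)[[t]]$. If $\chi(\al)=\ve$, then $e_\al$ acts on $1\in F(\BC\al)$ by $\ve$. So there is a $\bT$-linear map
\begin{equation}\label{e.expand}
V(\al,\ve)\to F(\BC\al)[[t]],\qquad 1\mapsto1,
\end{equation}
which we call the {\em expansion at $\chi$}.

\subsection{Pairings}
For the opposite orientation of $T$ these modules become the right modules $V'(\al,\ve)=\bT/(e_\al-\ve)\bT$ and $F'(\ell)=\W/\ell\W$.

\begin{lemma}\label{l.pair}
(a) If $\ell'\neq\ell$, there is a $\W$-balanced form $F'(\ell')\times F(\ell)\to\BC$ with $\la1,1\ra=1$. It satisfies $\la\gamma',\gamma\ra\ne0$ for all $\gamma',\gamma\in H_1(T;\BC)$ with $\gamma'\notin\ell'$ and $\gamma\notin\ell$.

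(b) If $\al,\beta$ is a basis of $H_1(T;\BZ)$, there is a $\bT$-balanced form $V'(\al,\ve)\times V(\al,\ve)\to\cO$ with $\la1,e_{n\beta}\ra=\delta_{n,0}$.
\end{lemma}

\begin{proof}
(a) The space $\W/(\ell'\W+\W\ell)$ has basis $1$. Define $\la w',w\ra$ to be the class of $w'w$. Write $\gamma=a+b$ with $0\ne a\in\ell'$ and $b\in\ell$. The class of $\gamma'\gamma$ is $[\gamma',a]\neq0$.

(b) The linear form $\lambda(e_{m\al+n\beta})=\ve^m\delta_{n,0}$ vanishes on $(e_\al-\ve)\bT$ and on $\bT(e_\al-\ve)$. Put $\la a',a\ra=\lambda(a'a)$.
\end{proof}

\subsection{The solid torus}
Let $U$ be a solid torus with meridian $\al$ and longitude $\beta$. Its skein module is the polynomial algebra on the core $z$, framed by $\beta$. Let $S_0=1$, $S_1=z$ and $S_{n+1}=zS_n-S_{n-1}$. The following is a restatement of a result of \cite{FG}.

\begin{proposition}\label{p.solid}
The formula $\Tr_U(S_{n-1})=(-1)^{n-1}(e_{n\beta}-e_{-n\beta})$ defines an injective $\cS(\partial U)$-linear map $\Tr_U:\cS(U)\to V(\al,1)$.
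\end{proposition}

\begin{proof}
The elements $e_{n\beta}$, $n\in\BZ$, form a basis of $V(\al,1)$, so the map is injective. The curve $\al$ multiplies both $S_{n-1}$ and its image by $-(q^{2n}+q^{-2n})$. The recursion for $S_n$ shows that the map commutes with $\beta$. The curves $\al,\beta$ generate $\cS(\partial U;\cK)$, see \cite{BP}, and both modules are free over $\cO$.
\end{proof}

\subsection{The pair of pants}
Let $P=\Pi\times S^1$, where $\Pi$ is a pair of pants. On each of the boundary tori $T_1,T_2,T_3$ let $f$ be the class of the fiber. Let $y_i\subset T_i$ be the boundary curve of $\Pi$, oriented so that $f\cdot y_i=1$.

\begin{proposition}\label{p.pants}
For each sign $\ve$ there is an $\cS(\partial P)$-linear map
\[
\Tr_P:\cS(P)\to V(f,\ve)^{\ot3},\qquad \emptyset\mapsto1\ot1\ot1 .
\]
\end{proposition}

\begin{proof}
Project a link generically to $\Pi$ and resolve all crossings. Disjoint simple curves in $\Pi$ can be isotoped into a collar of $\partial\Pi$. Hence $\emptyset$ generates $\cS(P)$ over $\cS(\partial P)$. It remains to show that if $u\in\cS(\partial P)$ annihilates $\emptyset$, then it annihilates $1\ot1\ot1$. Write
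\[
u=\sum_{m\in\BZ^3}c_m(e_{y_1},e_{y_2},e_{y_3})\ e_{m_1f}\ot e_{m_2f}\ot e_{m_3f},
\]
where the $c_m$ are Laurent polynomials, and put $|m|=m_1+m_2+m_3$. We must prove that $\sum\ve^{|m|}c_m=0$.

Attach three solid tori with meridians $y_i$, obtaining $S^2\times S^1$. By Proposition \ref{p.solid}, the skein module of their union has a basis $w_n=\bigotimes_i(e_{n_if}-e_{-n_if})$ with $n_i>0$. When the $n_i$ are large,
\[
w_nu=\sum_m c_m(v^{2n_1},v^{2n_2},v^{2n_3})\,w_{n+m}.
\]
By \cite{HP2}, $\cS(S^2\times S^1;\cK)$ has basis $\emptyset$, and $S_j$ applied to a fiber is zero for $j>0$. By the Clebsch--Gordan rule, if $n$ satisfies the strict triangle inequalities, then the image of $w_n$ is $\emptyset$ for odd $|n|$ and $0$ for even $|n|$. The image of $w_nu$ is zero. Therefore
\[
\sum_{m:\ |n+m|\ \mathrm{odd}}c_m(v^{2n_1},v^{2n_2},v^{2n_3})=0
\]
for all $n$ deep enough in the cone defined by the triangle inequalities. For either parity of $|n|$, the corresponding points are Zariski dense in $\cK^3$. Thus the sum of the $c_m$ over even $|m|$ and the sum over odd $|m|$ both vanish.
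\end{proof}

\section{The trace map of a hyperbolic piece}\label{s.hyp}

We compute the completion of the skein module of a cusped hyperbolic manifold at the holonomy representation. After a rescaling it becomes a module over Weyl algebras, which we identify.

\subsection{Statement}
Let $P$ have boundary tori $T_1,\dots,T_k$, $k\ge1$, and suppose its interior has a complete hyperbolic metric of finite volume. Let $\rho:\pi_1P\to\SL(\BC)$ be a lift of the holonomy. On $T_j$ it is conjugate to
\[
\gamma\mapsto o_j(\gamma)\begin{pmatrix}1&\tau_j(\gamma)\\0&1\end{pmatrix},
\]
where $o_j$ is a character with values $\pm1$ and $\tau_j:H_1(T_j;\BR)\to\BC$ is an isomorphism. Let $\ell_j\subset H_1(T_j;\BC)$ be the kernel of the complexification of $\tau_j$. It contains no nonzero real vector. We let $\bT(T_j)$ act on $F(\ell_j)[[t]]$ through $\iota_{o_j}$.

\begin{theorem}\label{t.hyp}
There is an $\cS(\partial P;\cO)$-linear map
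\[
\Tr_P:\cS(P;\cO)\to\big(F(\ell_1)\ot\dots\ot F(\ell_k)\big)[[t]]
\]
such that $\Tr_P(x)\equiv x(\rho)\,(1\ot\dots\ot1)$ modulo $t$ for every $x$.
\end{theorem}

Until Subsection \ref{ss.parity} the ground ring is $\BC[[h]]$. Choose a primitive class $\mu_j$ on $T_j$, normalize $\tau_j(\mu_j)=1$, and put
\[
u_j=o_j(\mu_j)(e_{\mu_j}+e_{-\mu_j})-2\in\cS(T_j).
\]
We use Thurston's theorem that the scheme $X(P)$ is smooth of dimension $k$ at $\rho$, with the traces of $\mu_1,\dots,\mu_k$ as local coordinates; see \cite[Appendix B]{BoP} and \cite[Chapter 8]{Kap}.

\subsection{Completions}
Let $\cA$ be a $\BC[[h]]$-algebra such that $\cA/h\cA$ is commutative and finitely generated over $\BC$, and let $\fm\ni h$ be a maximal ideal. For a finitely generated $\cA$-module $N$ let $\widehat N$ be its $\fm$-adic completion.

\begin{lemma}\label{l.complete}
Suppose that for each $i$ the surjection $h^i:N/hN\to h^iN/h^{i+1}N$ becomes bijective after localization at $\fm$. Then $\widehat N$ is $h$-adically complete and has no $h$-torsion, and $\widehat N/h\widehat N$ is the completion of $N/hN$.
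\end{lemma}

\begin{proof}
Filter $\cA/h^n\cA$ by the ideals $\sum_ih^i\fm^{d-2i}$, $d\ge0$, where non-positive powers of $\fm$ mean $\cA$. They define the $\fm$-adic topology. In the Rees algebra, with variable $\xi$, the elements $h,h\xi,h\xi^2$ are central and nilpotent, and the quotient by them is commutative and finitely generated. So the Rees algebra is Noetherian, the Artin--Rees lemma holds, and completion is exact on finitely generated $\cA/h^n\cA$-modules. By hypothesis, the successive quotients of the $h$-adic filtration of the completion of $N/h^nN$ are then identified, by powers of $h$, with the completion of $N/hN$. Pass to the limit over $n$.
\end{proof}

\subsection{The completed skein module}

\begin{proposition}\label{p.local}
There are an $\cS(\partial P)$-module $\cM=\BC[[u_1,\dots,u_k,h]]$, on which each $u_j$ acts by multiplication, and an $\cS(\partial P)$-linear map $\cS(P)\to\cM$ sending $\emptyset$ to $1$. Modulo $h$ this map is the Taylor expansion of functions on $X(P)$ at $\rho$, and $\cS(\partial P)$ acts by multiplication by such expansions.
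\end{proposition}

\begin{proof}
Choose a Heegaard splitting $P=C\cup_\Sigma H$ of genus $g$, where $H$ is a handlebody and $C$ is obtained by adding 1-handles to $\partial P\times[0,1]$. Let $\cA=\cS(\Sigma)$. Then $\cS(C)=\cA/I_C$ and $\cS(H)=\cA/I_H$ for a right ideal $I_C$ and a left ideal $I_H$. Attaching 2-handles imposes exactly the handle slide relations \cite{HP1}, so
\[
\cS(P)=\cA/(I_C+I_H).
\]
In particular $X(P)$ is the intersection of the subschemes $X(C)$ and $X(H)$ of $X(\Sigma)$.

Since $\rho$ is irreducible, $X(\Sigma)$ and $X(H)$ are smooth at $\rho$, of dimensions $6g-6$ and $3g-3$. The group $\pi_1C$ is the free product of $k$ copies of $\BZ^2$ and $g-k$ copies of $\BZ$. The scheme of commuting pairs in $\SL(\BC)$ is smooth of dimension 4 at any non-central pair. Hence $X(C)$ is smooth at $\rho$, of dimension $3g-3+k$. As $X(P)$ is smooth of dimension $k$, the intersection is transverse.

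We complete at the maximal ideal of $\cA$ given by $\rho$. Lemma \ref{l.complete} applies to $\cA$ and $\cS(H)$, which are free over $\BC[[h]]$. It also applies to $\cS(C)$. Indeed, suppose $h^ix\in h^{i+1}\cS(C)$. Every Dehn filling of the $k$ tori turns $C$ into a handlebody, and the image of $x$ in its free skein module is divisible by $h$. So the function $x\bmod h$ vanishes on all representations which kill a slope on each $T_j$. These are Zariski dense, because diagonal pairs killing a slope are dense among diagonal pairs, whose conjugates are dense among commuting pairs. Thus $x\bmod h$ is nilpotent, and it is zero in the regular local ring at $\rho$.

Choose $a_1,\dots,a_{3g-3-k}\in I_C$ and $b_1,\dots,b_{3g-3}\in I_H$ lifting local equations of $X(C)$ and $X(H)$. Isotope the curves $\mu_j$ through $C$ to disjoint curves on $\Sigma$, so that $u_j\in\cA$. By transversality $(a,u,b)$ are local coordinates on $X(\Sigma)$. By Lemma \ref{l.complete}, each element of $\widehat\cA$ is a unique infinite linear combination of the ordered monomials
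\[
h^i\,a^{\mathbf l}u^{\mathbf m}b^{\mathbf n}.
\]
The monomials with $\mathbf l=0$ have the same property in the completion of $\cS(C)$, and the others lie in $I_C$. So the kernel $\widehat I_C$ of the map from $\widehat\cA$ to that completion consists of the series in the monomials with $\mathbf l\ne0$. In the same way $\widehat I_H$ consists of the series in the monomials with $\mathbf n\ne0$. Hence
\[
\cM:=\widehat\cA/(\widehat I_C+\widehat I_H)=\BC[[u_1,\dots,u_k,h]].
\]
The left action of $\cS(\partial P)$ on $\cS(C)$ commutes with the right action of $\cA$. It therefore passes to the completion and to $\cM$, and it has the stated properties.
\end{proof}

\subsection{Rescaling}
Let $\W_j^+$ be the even part of $\W(T_j)$. It is generated by its elements of degree at most 2. Denote by $x_j$ the class $\mu_j$ viewed in $\W(T_j)$, and choose $\partial_j\in\ell_j$ with $[\partial_j,x_j]=1$. Then $F(\ell_j)=\BC[x_j]$, with $\partial_j$ acting as the derivative.

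\begin{proposition}\label{p.rescale}
There are $\kappa_1,\dots,\kappa_k\in\{0,1\}$ and an $\cS(\partial P)$-linear map
\[
\Psi:\cS(P)\to\BC[x_1,\dots,x_k][[h]]
\]
such that $\Psi(x)\equiv x(\rho)\,x_1^{\kappa_1}\cdots x_k^{\kappa_k}$ modulo $h$ for every $x$.
\end{proposition}

\begin{proof}
{\em Step 1: completing the boundary algebras.}
Let $\fn_j\subset\cS(T_j)$ be the maximal ideal generated by $h$ and the elements
\[
u_\gamma=o_j(\gamma)(e_\gamma+e_{-\gamma})-2,\qquad\gamma\in H_1(T_j;\BZ).
\]
Since $[u_\al,u_\beta]=(v^{\al\cdot\beta}-v^{-\al\cdot\beta})(u_{\al+\beta}-u_{\al-\beta})$, we have $[\fn_j,\fn_j]\subset h\fn_j$. Let $\fa=(u_1,\dots,u_k,h)$. Proposition \ref{p.local} gives $\fn_j\cM\subset\fa\cM$. Commuting an element of $\fn_j$ past the $u_i$, we get by induction
\begin{equation}\label{e.raise}
\fn_j\,\fa^n\cM\subset\fa^{n+1}\cM .
\end{equation}
So the $\fn_j$-adic completion of $\cS(T_j)$ acts on $\cM$.

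Let $\B_j$ be the algebra of series $\sum_{n\geq0} h^nw_n$ with $w_n\in\W_j^+$ of degree at most $2n$. It is a complete local algebra, and the $N$-th power of its maximal ideal consists of the series starting at $n=N$. The map $\iota_{o_j}$ extends to a homomorphism from the completion of $\cS(T_j)$ to $\B_j$. Modulo $h$ it is the identification of the completed local ring of $(\BC^*)^2/\pm$ at $o_j$ with the ring of even power series in two variables. Both algebras are $h$-adically complete without $h$-torsion, so it is an isomorphism. Thus $\B_j$ acts on $\cM$, and its maximal ideal satisfies \eqref{e.raise}.

\smallskip
{\em Step 2: dividing by $h$.}
Let $\cM^\flat=\bigcup_nh^{-n}\fa^n\cM\subset\cM[h^{-1}]$. Its $h$-adic completion is
\[
\cN=\BC[s_1,\dots,s_k][[h]],\qquad s_j=u_j/h .
\]
The composite $\cS(P)\to\cM\to\cN/h\cN$ sends $x$ to the constant $x(\rho)$. The algebra $\W_j^+\subset\B_j[h^{-1}]$ acts on $\cM[h^{-1}]$. If $w\in\W_j^+$ has degree at most 2, then $hw$ is in the maximal ideal of $\B_j$. By \eqref{e.raise}, $w$ preserves $\cM^\flat$. So the algebras $\W_j^+$ act on $\cN$, and they commute with each other. A series in $\B_j$ starting at $n=N$ maps $\cM^\flat$ into $h^N\cM^\flat$. Hence $\cS(T_j)$ acts on $\cN$ through $\iota_{o_j}:\cS(T_j)\to\W_j^+[[h]]$.

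\smallskip
{\em Step 3: the module $\cN/h\cN$.}
We have $\iota_{o_j}(u_\gamma)=h\gamma^2+O(h^2)$. In particular $x_j^2$ acts on $\cN/h\cN$ as multiplication by $s_j$. For a representation $\rho'$ near $\rho$, the logarithms of $o_j(\gamma)\rho'(\gamma)$ and $o_j(\mu_j)\rho'(\mu_j)$ commute, and the second is nonzero. So they are proportional, and at $\rho$ the ratio is $\tau_j(\gamma)$. Taking traces gives
\[
u_\gamma\cdot1-\tau_j(\gamma)^2u_j\in h\cM+\fa^2\cM .
\]
After division by $h$, this says that $\gamma^2-\tau_j(\gamma)^2x_j^2$ sends $1\in\cN/h\cN$ to a constant. Together with $1$, these elements span the same subspace of $\W_j^+$ as $1$, $\partial_j^2$ and $E_j:=x_j\partial_j$. Thus $\partial_j^2\cdot1=c_j$ and $E_j\cdot1=\kappa_j$ for some scalars $c_j,\kappa_j$. The identities
\begin{equation}\label{e.sl2}
[E_j,\partial_j^2]=-2\partial_j^2,\qquad[E_j,x_j^2]=2x_j^2,\qquad x_j^2\partial_j^2=E_j(E_j-1)
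\end{equation}
imply that $c_j=0$ and $\kappa_j\in\{0,1\}$. They also show that $E_j$ acts on the monomial $s^{\mathbf m}$ by $\kappa_j+2m_j$.

\smallskip
{\em Step 4: lifting.}
By Step 3 the commuting operators $E_j$ are locally finite on $\cN/h^n\cN$, with eigenvalues in $\kappa_j+2\BZ_{\ge0}$. Project $1$ to their joint generalized eigenspace with eigenvalues $(\kappa_1,\dots,\kappa_k)$. These projections are compatible as $n$ varies, and define $\omega\in\cN$ with $\omega\equiv1$ modulo $h$. Since $\kappa_j-2$ is not an eigenvalue, $\partial_j^2\omega=0$. By \eqref{e.sl2} we get $E_j(E_j-1)\omega=0$, hence $E_j\omega=\kappa_j\omega$.

The quotient of $\W_j^+$ by the left ideal generated by $\partial_j^2$ and $E_j-\kappa_j$ is $x_j^{\kappa_j}\BC[x_j^2]$. We obtain a map
\[
\big(x_1^{\kappa_1}\cdots x_k^{\kappa_k}\,\BC[x_1^2,\dots,x_k^2]\big)[[h]]\to\cN,\qquad x_1^{\kappa_1}\cdots x_k^{\kappa_k}\mapsto\omega,
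\]
which is linear over each $\W_j^+[[h]]$. It is bijective modulo $h$, hence bijective. Let $\Psi$ be the composite of $\cS(P)\to\cN$ with its inverse.
\end{proof}

\subsection{Parity}\label{ss.parity}
The exponents $\kappa_j$ are determined by a Dehn filling.

\begin{proof}[Proof of Theorem \ref{t.hyp}]
Extend $\Psi$ to $\cS(P;\cO)$. We have to show that all $\kappa_j$ are zero. Suppose that $\kappa_1=1$. Choose a basis $\al,\beta$ of $H_1(T_1;\BZ)$ with $o_1(\al)=1$, and let $Y=U\cup_{T_1}P$, where $U$ is a solid torus with meridian $\al$. The expansion at $o_1$ of $\Tr_U(\emptyset)$ is $2o_1(\beta)\,t\beta+O(t^3)$.

Compose $\Psi$ with the extraction of the coefficient of $x_2^{\kappa_2}\cdots x_k^{\kappa_k}$, which gives a map to $F(\ell_1)[[t]]$. As $\BC\al\ne\ell_1$, we can pair this map with the expansion of $\Tr_U$ by Lemma \ref{l.pair}(a). Divide the result by $t$. By Theorem \ref{t.split} we get a linear form $\psi$ on $\cS(Y;\cK)$ such that, for links $L\subset P$,
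\[
\psi(L)\in c\,L(\rho)+t\cO,\qquad c=2o_1(\beta)\la\beta,x_1\ra\neq0 .
\]
For every $\gamma\in\pi_1P$, a knot representing $\gamma$ is isotopic in $Y$ to a knot in $P$ representing $\gamma\al$. Hence $\tr\rho(\gamma\al)=\tr\rho(\gamma)$ for all $\gamma$. Since $\rho$ is irreducible this forces $\rho(\al)=1$, which is impossible because $\tau_1(\al)\neq0$.
\end{proof}

\section{Gluing the trace maps}\label{s.glue}

In this section $M$ is closed, irreducible and toroidal, with $b_1(M)=0$. We cut $M$ into the pieces studied above and contract their trace maps to a linear form on the skein module of $M$.

\subsection{Decomposition into blocks}
Every torus in $M$ separates. Choose a maximal family of disjoint, pairwise non-parallel incompressible tori. In each complementary piece, every incompressible torus is parallel to the boundary. By Thurston's hyperbolization theorem the piece is hyperbolic or Seifert, see \cite{AFW}. In the Seifert case it has a fibration over a pair of pants, over an annulus with one cone point, or over a disk with two cone points. The last case includes the twisted $I$-bundle over the Klein bottle. Fix such fibrations and cut out neighborhoods of the singular fibers.

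This divides $M$ into {\em blocks}, which are hyperbolic manifolds, copies of $\Pi\times S^1$, and solid tori. A torus between two blocks is called {\em singular} if one of the blocks is a solid torus, {\em vertical} if both are copies of $\Pi\times S^1$ and their fibers are isotopic on the torus, and {\em transverse} otherwise. The vertical and transverse tori form the original family, so there is at least one of them. Each side of such a torus contains a piece with connected boundary. Therefore each side contains a hyperbolic block or a solid torus block.

\subsection{Signs}
Fix a spin structure on $M$, viewed as a class in $H^1(\mathrm{Fr}(M);\{\pm1\})$ which is nontrivial on the fibers of the oriented frame bundle $\mathrm{Fr}(M)$. For each torus $T$ of the decomposition, a translation invariant frame field of $T$ together with a normal vector gives a section $T\to\mathrm{Fr}(M)$. Pulling back gives a character $o_T:H_1(T;\BZ)\to\{\pm1\}$. Its value on an essential simple curve is the value of the spin structure on that curve, framed by its tangent vector and the normal to $T$. Part (c) below is the usual relation between spin structures and lifts, compare \cite{MP}.

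\begin{lemma}\label{l.sign}
(a) For a block $P=\Pi\times S^1$, the sign $\ve_P=o_T(f)$ is the same for the three tori $T\subset\partial P$.

(b) Let $T\subset\partial P$ be singular, and let $\al,\beta$ be the meridian and a longitude of its solid torus. There is a character $\chi_T:H_1(T;\BZ)\to\BC^*$ with $\chi_T(\al)=1$, $\chi_T(f)=\ve_P$ and $\chi_T(\beta)\neq\pm1$.

(c) For a hyperbolic block $P$, the holonomy has a lift $\rho_P$ with $\tr\rho_P(\gamma)=2o_T(\gamma)$ for every $T\subset\partial P$ and $\gamma\in\pi_1T$.
\end{lemma}

\begin{proof}
(a) The three framed fibers are isotopic in $P$.

(b) Orient $\beta$ so that $f=a\beta+b\al$ with $a\ge2$. We need a solution of $z^a=\ve_P$ other than $\pm1$. It exists if $a\geq3$. If $a=2$ then $b$ is odd, so $\ve_P=o_T(\al)$. The framing of $\al$ makes one full turn relative to a frame field on the meridian disk. Hence $\ve_P=-1$, and we take $z=\sqrt{-1}$.

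(c) The orthonormal frame bundle of the interior of $P$ is $\Gamma\backslash\mathrm{PSL}_2(\BC)$, where $\Gamma$ is the holonomy group. Its fundamental group is the preimage of $\Gamma$ in $\SL(\BC)$. The spin structure is a character of this preimage which is nontrivial on $-1$, so its kernel is a lift of $\Gamma$. A peripheral curve with its translation invariant framing represents the preimage of trace $2$. This element lies in the kernel exactly when $o_T(\gamma)=1$.
\end{proof}

\subsection{The linear form}
We attach a number $\tr_0(\gamma)$ to knots $\gamma$ of three kinds. If $\gamma$ lies in a hyperbolic block $P$, let $\tr_0(\gamma)=\tr\rho_P(\gamma)$. If it lies in a solid torus block with boundary $T$, let $\tr_0(\gamma)=\chi_T(\gamma)+\chi_T(\gamma)^{-1}$. If it lies in a one-sided collar of a transverse torus $T$, let $\tr_0(\gamma)=2o_T(\gamma)$.

\begin{theorem}\label{t.form}
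There is a $\cK$-linear form $\phi:\cS(M;\cK)\to\cK$ which takes values in $\cO$ on links disjoint from the tori of the decomposition, and has the following properties.

(a) If all components $\gamma_i$ of a link $L$ are of the three kinds above, then $\phi(L)\equiv\prod_i(-\tr_0(\gamma_i))$ modulo $t$.

(b) Let $T$ be vertical and let $f,y$ be a basis of $H_1(T;\BZ)$. If $L$ lies in a one-sided collar of $T$ and consists of $n$ components homotopic there to $y$, then $\phi(L)$ is congruent modulo $t$ to the constant term of $(-Y-Y^{-1})^n\in\BZ[Y^{\pm1}]$.
\end{theorem}

\begin{proof}
Take the trace maps of all blocks, using the sign $\ve_P$ in Proposition \ref{p.pants} and the lift $\rho_P$ in Theorem \ref{t.hyp}. Each torus $T$ carries two modules, one from each side, and we pair them as follows.

If $T$ is vertical, the modules are $V'(f,\ve)$ and $V(f,\ve)$ with the same sign $\ve=o_T(f)$. We use Lemma \ref{l.pair}(b).

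If $T$ is singular, we expand both modules at $\chi_T$ by \eqref{e.expand}. The lines $\BC\al$ and $\BC f$ are distinct, and we use Lemma \ref{l.pair}(a).

If $T$ is transverse, we expand at $o_T$ the module of any side which is a copy of $\Pi\times S^1$. The two modules are now $F'(\ell')[[t]]$ and $F(\ell)[[t]]$, and $\bT$ acts on both through $\iota_{o_T}$. We claim that $\ell'\ne\ell$. If neither side is hyperbolic, the lines are spanned by different fibers. If exactly one side is hyperbolic, exactly one line contains a nonzero real vector. If both are hyperbolic, observe that the kernel of $\tau$ determines $\tau$ up to a complex scalar. It therefore determines the orientation of $T$ pulled back from $\BC$, and the two sides induce opposite orientations. This proves the claim, and we use Lemma \ref{l.pair}(a).

Contract the trace maps with these pairings, modulo each power of $t$. The result is an $\cO$-valued multilinear form on the skein modules of the blocks, balanced over every $\cS(T)$. By Theorem \ref{t.split} it defines a linear form on $\cS(M;\cK)$.

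Modulo $t$, the empty link of a solid torus block is sent to $(\chi_T(\beta)-\chi_T(\beta)^{-1})\cdot1$, which is nonzero. The empty link of any other block is sent to $1\ot\dots\ot1$. All pairings have $\la1,1\ra=1$. So the value of the form on $\emptyset$ is a unit of $\cO$, and we divide by it to get $\phi$.

A link in a solid torus block or in a collar of $T$ has the form $a\cdot\emptyset$ with $a\in\cS(T)$. Modulo $t$, the element $\iota_\chi(a)$ is the scalar $a(\chi\oplus\chi^{-1})$. Together with Theorem \ref{t.hyp} this gives (a). In (b) we have $a\equiv(-e_y-e_{-y})^n$ modulo $t$, and the claim follows from $\la1,e_{my}\ra=\delta_{m,0}$.
\end{proof}

\section{The classical limit}\label{s.classical}

We show that a linear form with bounded denominators is supported on the character variety, and that $\phi$ is not. We then treat essential spheres and prove the remaining results of the introduction.

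\subsection{Forms with bounded denominators}
For a framed link $L=\gamma_1\cup\dots\cup\gamma_r$ and $g\in\BC[z_1,\dots,z_r]$, let $g(L)$ be the skein obtained by replacing $z_i^n$ with $n$ parallel copies of $\gamma_i$. Let
\[
Z(L)=\{(-\tr\rho(\gamma_1),\dots,-\tr\rho(\gamma_r))\mid\rho:\pi_1M\to\SL(\BC)\},
\]
and let $\fb(L)$ be the ideal of polynomials vanishing on $Z(L)$.

\begin{proposition}\label{p.support}
Let $M$ be closed, and let $\phi:\cS(M;\cO)\to t^{-m}\cO$ be $\cO$-linear, with $m\geq 0$. For every link $L\subset M$ there are a framing of $L$ and an integer $N$ such that $\phi(g(L))\in t\cO$ for all $g\in\fb(L)^N$.
\end{proposition}

\begin{proof}
Isotope $L$ into a Heegaard surface $\Sigma$ and give it the surface framing. Let $\cA=\cS(\Sigma;\cO)$. The map $g\mapsto g(L)$ is an algebra homomorphism to $\cA$. The kernels $I_1,I_2$ of the maps from $\cA$ to the skein modules of the two handlebodies are a right and a left ideal, and $\phi$ vanishes on both.

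As $\cA/t\cA$ is commutative, $J=I_1+I_2+t\cA$ is a two-sided ideal. Its zeros in $X(\Sigma)$ are the characters whose semisimple representatives factor through both handlebodies, that is, the characters of $M$. By the Nullstellensatz a power of $\fb(L)$ is mapped into $J$.

Next we claim that
\[
J^{n+2}\subset I_1+I_2+tJ^n\qquad(n\ge0).
\]
Let $w$ be a product of $n+1$ elements of $J$. Then $I_1w\subset I_1$ and $t\cA w\subset tJ^n$. For $b\in I_2$ write $bw=wb+[b,w]$. The first term is in $I_2$. By the Leibniz rule, the second is a sum of products in which one factor of $w$ is replaced by an element of $t\cA$, so it is in $tJ^n$. This proves the claim.

By induction $J^{2m+2}\subset I_1+I_2+t^{m+1}\cA$, and $\phi$ maps the right hand side into $t\cO$.
\end{proof}

\subsection{Bending}
Let $n_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. For $2\times2$ matrices $a,b$ over any field,
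\begin{equation}\label{e.bend}
\tr(a\,n_sb\,n_s^{-1})=\tr(ab)+\big(a_{21}(b_{22}-b_{11})+b_{21}(a_{11}-a_{22})\big)s-a_{21}b_{21}s^2 .
\end{equation}
A non-central matrix has a conjugate which is not upper triangular. Hence, if $k$ is algebraically closed and $a,b\in\SL(k)$ are non-central, then $\tr(agbg^{-1})$ takes infinitely many values as $g$ ranges over $\SL(k)$.

\begin{lemma}\label{l.bend}
Let $M=M_1\cup_TM_2$ and let $\rho:\pi_1M\to\SL(\BC)$. Suppose two generators of $\pi_1T$ have traces in $\{\pm2\}$, and each $\pi_1M_i$ contains an element $c_i$ whose trace is not $\pm2$. Then $X(M)$ is infinite.
\end{lemma}

\begin{proof}
The hypotheses involve only traces, so we may assume that $\rho$ is diagonal or irreducible. Conjugating $\rho|_{\pi_1M_2}$ by an element centralizing $\rho(\pi_1T)$ gives a new representation of $\pi_1M$. If $\rho(\pi_1T)$ is central, this produces infinitely many values of the trace of $c_1c_2$.

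Otherwise $\rho$ is irreducible, and we may assume that $\rho(\pi_1T)$ consists of matrices $\pm n_s$. One side, say $\pi_1M_1$, contains an element whose image $a$ has $a_{21}\ne0$. Put $b=\rho(c_2)$. Either $b_{21}\neq0$, or $b$ is triangular with $b_{11}\ne b_{22}$. In both cases \eqref{e.bend} is not constant in $s$.
\end{proof}

\subsection{Incompressible tori}

\begin{theorem}\label{t.unbounded}
Suppose $M$ is closed, irreducible and toroidal, and $X(M)$ is finite. Then $b_1(M)=0$, and the values on links of the form $\phi$ of Theorem \ref{t.form} have poles of arbitrarily high order.
\end{theorem}

\begin{proof}
If $b_1(M)>0$ there are infinitely many diagonal characters. So $b_1(M)=0$ and $\phi$ is defined. Suppose its values on links lie in $t^{-m}\cO$. Then Proposition \ref{p.support} applies, and each set $Z(L)$ is finite.

Assume first that there is a vertical torus $T$. Let $L$ be the curve $y$ of Theorem \ref{t.form}(b), pushed off $T$. The ideal $\fb(L)^N$ contains a nonzero polynomial $g$, say of degree $d$. Choose a polynomial $g'$ with $g'(-Y-Y^{-1})=Y^d+Y^{-d}$. The constant term of $(gg')(-Y-Y^{-1})$ is nonzero. By Theorem \ref{t.form}(b), $\phi((gg')(L))\notin t\cO$, a contradiction.

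If there is no vertical torus, there is a transverse torus $T$. On each side of $T$ choose a knot $c_i$ with $\tr_0(c_i)\neq\pm2$. We can take the core of a solid torus block, or a knot representing a loxodromic element in a hyperbolic block. Let $L$ consist of $c_1$, $c_2$, and two generators of $\pi_1T$ placed on different parallel copies of $T$. Let $z^0\in\BC^4$ be the vector of the values of $-\tr_0$ on these knots. By Theorem \ref{t.form}(a), $\phi(g(L))\equiv g(z^0)$ modulo $t$ for every $g$ and every framing. So $\fb(L)^N$ vanishes at $z^0$, and $z^0\in Z(L)$. A representation realizing $z^0$ satisfies the hypotheses of Lemma \ref{l.bend}. Thus $X(M)$ is infinite, a contradiction.
\end{proof}

\begin{example}
Glue two trefoil exteriors so that the meridian of each is identified with the fiber of the other. This is one of the manifolds of \cite{Mo}, and it has no irreducible $\SL(\BC)$-representation. Its decomposition has one transverse torus and four singular ones. On each side $\tr_0$ agrees with the character of a lift of the modular representation of the trefoil group, for which the fiber is central and the meridian is a nontrivial parabolic. The two representations have the same traces on the torus, but their restrictions to it are not conjugate.
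\end{example}

\subsection{Essential spheres and finite generation}

\begin{theorem}\label{t.main}
If a closed 3-manifold $M$ contains an incompressible torus or an essential sphere, then $\cS(M)$ is neither finitely generated nor free over $\cR$.
\end{theorem}

\begin{proof}
Since $\cS(M;\BQ(q))$ is finite-dimensional \cite{GJS,BD2}, a free $\cS(M)$ would be finitely generated. So suppose that $\cS(M)$ is finitely generated.

For any field $k$, a representation $\pi_1M\to\SL(k)$ defines an algebra homomorphism $\cS(M;k)\to k$ at $q=-1$, and distinct homomorphisms are linearly independent. Hence $M$ has finitely many characters over every field. In particular $b_1(M)=0$. Moreover the traces of a complex representation generate a quotient ring of $\cS(M;\BZ)$, so they are algebraic integers.

If $M$ is irreducible, Theorem \ref{t.unbounded} gives a contradiction, since an $\cR$-linear map from a finitely generated module to $\cK$ has bounded denominators.

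Otherwise $M=M_1\#M_2$ with $M_i\ne S^3$. We claim that each $\pi_1M_i$ has a nontrivial representation in $\SL(\overline{\mathbb F}_2)$. This is clear if $H_1(M_i;\BZ)\ne0$, because $\SL(\overline{\mathbb F}_2)$ has elements of every prime order. If $M_i$ is an integral homology sphere, then by Zentner's theorem \cite{Ze} it has an irreducible representation in $\SL(\BC)$. It pulls back to $\pi_1M$, so its traces are algebraic integers. By \cite{Ba} it is conjugate into $\SL$ of the ring of integers of a number field. The kernel of reduction modulo a prime above 2 is residually a finite 2-group, and so contains no nontrivial perfect subgroup. The reduced representation is therefore nontrivial.

The group $\SL(\overline{\mathbb F}_2)$ has trivial center. By the observation following \eqref{e.bend}, conjugating the representation of one free factor of $\pi_1M$ gives infinitely many characters over $\overline{\mathbb F}_2$. This is a contradiction.
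\end{proof}

\begin{corollary}\label{c.conj}
Let $M$ be a closed 3-manifold which is not hyperbolic. Then $\cS(M)$ is finitely generated over $\cR$ if and only if $M$ is irreducible and non-Haken.
\end{corollary}

\begin{proof}
By the geometrization theorem (see \cite{AFW}), $M$ contains an essential sphere, contains an incompressible torus, or is Seifert. In the first two cases both conditions fail, by Theorem \ref{t.main}. For Seifert manifolds the equivalence is the main theorem of \cite{DKS2}.
\end{proof}

\end{document}
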